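\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Closed negatively curved three-manifolds in $\R^6$]{Branched covers of the Clifford torus and closed three-manifolds of negative curvature in $\R^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\R^6$ contains closed embedded three-manifolds whose sectional curvature is everywhere negative. They can be taken real analytic, and they realize infinitely many topological types. By a theorem of Chern and Kuiper, no such manifold can be immersed in $\R^5$. Hence the Chern--Kuiper bound is optimal for strictly negative curvature in dimension three, as Rozendorn showed for surfaces in 1962.

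The examples are obtained by deforming a branched double cover of the Clifford torus. A first deformation, with logarithmic poles along the branch locus, makes the curvature negative away from it. A second one resolves the branching and absorbs the poles.
\end{abstract}

\maketitle

\section{Introduction}

A closed manifold without positive curvature needs large codimension in order to sit in Euclidean space. Tompkins \cite{tompkins} proved that a closed flat $n$-manifold has no smooth isometric immersion in $\R^{2n-1}$. Chern and Kuiper \cite{chernkuiper}, for $n\leq 3$, and Otsuki \cite{otsuki}, for all $n$, extended this to closed manifolds of sectional curvature $K\leq 0$. Their theorem has since been generalized in many directions, see \cite{oneill} and the account in \cite{cfm}. In the class $K\leq 0$ it cannot be improved, because of the \emph{Clifford torus} $S^1\times\dots\times S^1\subset\R^{2n}$.

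The Clifford torus is flat, and it leaves open the problem studied here: \emph{does $\R^{2n}$ contain a closed $n$-manifold of strictly negative sectional curvature?}

\subsection*{Negative curvature in the least codimension}

For $n=2$ the answer is positive. Rozendorn \cite{rozendorn} constructed a closed surface of negative curvature in $\R^4$, and a recent preprint \cite{openai} shows that every closed Riemannian surface has an isometric immersion in $\R^4$. Products of such surfaces and of circles have dimension equal to their codimension, but they always have planes of zero curvature.

For $n\geq 3$, closed examples in larger codimension are provided by the theorem of Nash \cite{nash} and its refinements, surveyed in \cite{gromovnash}. For instance, G\"unther's bound \cite{gunther} places every closed hyperbolic three-manifold in $\R^{14}$. In codimension $n$, Guimar\~aes \cite{guimaraes} has recently constructed isometric immersions of hyperbolic $n$-space in $\R^{2n}$. These are complete but not compact. We know of no earlier closed example in $\R^{2n}$ for any $n\geq3$. Our main result settles the case $n=3$.

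\begin{theorem}\label{thm main}
There is a sequence of closed, connected, orientable three-manifolds $M_N$, $N\geq 1$, no two of which are homotopy equivalent, such that every $M_N$ has a smooth embedding in $\R^6$ whose induced metric has negative sectional curvature. The image can be taken in any given neighborhood of the Clifford torus.
\end{theorem}

Since negative curvature is an open condition, two consequences follow.

\begin{cor}\label{cor euclidean}
The space $\R^q$ contains a closed real analytic three-dimensional submanifold of negative sectional curvature if and only if $q\geq 6$.
\end{cor}

\begin{cor}\label{cor riemannian}
Every Riemannian manifold of dimension at least six contains a closed embedded three-manifold of negative sectional curvature.
\end{cor}

We do not prescribe the induced metric, and the curvature of our examples is far from constant. The construction also uses the dimension in an essential way, and it does not decide the problem for $n\geq 4$.

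\subsection*{Deformations of a branched Clifford torus}

The manifold $M_N$ is a double cover of the three-torus, branched along a link $L$ made of circles in the three coordinate directions. Producing negative curvature by branched covers is a well-known idea, see \cite{gromovhyp,gromovthurston}, and the pattern of three skew families of lines is the one in Thurston's description of the Borromean rings \cite[Chapter 13]{thurston}. Those constructions are intrinsic. The difficulty here is to obtain the metric from a map to $\R^6$.

We only vary the radii of the three circles of the Clifford torus. To first order, a variation $u=(u_1,u_2,u_3)$ of the radii changes the curvature by $-\sigma(u)$, where $\sigma$ is the operator which in elasticity expresses a stress tensor through Maxwell's stress functions \cite{maxwell}. The tensor $\sigma(u)$ has mean zero when $u$ is smooth on the torus, so it cannot be positive definite. We show that it can be positive definite on the complement of $L$ if $u$ has logarithmic poles along $L$. Moreover, such a \emph{potential} $\ph$ can be chosen so that a neighborhood of each component of $L$ remains a submanifold of revolution. This reduces the local problem to a problem on surfaces.

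We then resolve the branching by a second variation $w$, with $\sigma(w)=0$, modelled on the complex curve $z\mapsto(z^2,z)$. The deformation is essentially $\delta\ph+\eps w$, and the two parameters are subject to opposite requirements. Far from $L$, the negative curvature created by $\ph$ must exceed the quadratic error created by $w$, which needs $\delta\gg\eps^2$. Near $L$, the poles of $\ph$ must be truncated. This creates positive curvature, which the negative curvature of the resolution absorbs if $\delta\ll\eps^{4/3}$. We take $\delta=\eps^{3/2}$.

\subsection*{Organization of the paper}
Section \ref{sec graphs} collects the curvature formulas that we need, and Section \ref{sec cover} defines the manifolds $M_N$. The potential is constructed in Section \ref{sec potential}. Section \ref{sec resolution} treats a neighborhood of the branch locus. Theorem \ref{thm main} and its corollaries are proved in Section \ref{sec existence}.

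\section{Radial graphs over the Clifford torus}\label{sec graphs}

Let $\T^3=(\R/2\pi\Z)^3$, with coordinates $x_1,x_2,x_3$, and let $e_1,e_2,e_3$ be the standard basis of $\R^3$. Throughout the paper, $(j,k,l)$ is a cyclic permutation of $(1,2,3)$. The symbols $\nabla$, $D^2$ and $\Delta$ refer to the Euclidean metric. The Hessian for another metric $h$ is denoted by $\Hess_h$, and its determinant is taken with respect to $h$.

\begin{defi}
Let $M$ be a three-manifold with a smooth map $x:M\to\T^3$. The \emph{radial graph} of a smooth function $u:M\to(-1,1)^3$ is the map
$$f_u=\big((1+u_1)e^{ix_1},(1+u_2)e^{ix_2},(1+u_3)e^{ix_3}\big):M\to\C^3=\R^6\,.$$
\end{defi}

The pull-back of the Euclidean metric by $f_u$ is
\begin{equation}\label{eq metric}
g_u=\sum_{l=1}^3\big((1+u_l)^2dx_l^2+du_l^2\big)\,,
\end{equation}
and $f_u$ is an immersion exactly where $g_u$ is positive definite.

\subsection{The linearized curvature}
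Where $x$ is a local diffeomorphism, we regard $u$ as a function of $x$ and define a quadratic form on $\R^3$ by
\begin{equation}\label{eq sigma}
\sigma(u)(n,n)=\sum_{l=1}^3 D^2u_l\,(n\times e_l,n\times e_l)\,.
\end{equation}
Its coefficients are
\begin{equation}\label{eq sigma coeff}
\sigma(u)_{ll}=\partial_k^2u_j+\partial_j^2u_k\,,\qquad \sigma(u)_{jk}=-\partial_j\partial_k u_l\,.
\end{equation}

\begin{lemma}\label{lemma linear}
There are constants $c_0,C_0>0$ with the following property. Suppose that $J=|u|+|\nabla u|+|D^2u|$ is at most $c_0$ at a point. Then, for every Euclidean unit vector $n$, the sectional curvature of $g_u$ on the Euclidean orthogonal plane $n^\perp$ at that point satisfies
$$\big|K(n^\perp)+\sigma(u)(n,n)\big|\leq C_0J^2\,.$$
\end{lemma}
\begin{proof}
By the Gauss equation, $K(n^\perp)$ is a smooth function of $n$ and of the $2$-jet of $u$. It does not depend on $x$, since translations of $\T^3$ are induced by isometries of $\C^3$, and it vanishes on the zero jet. By Taylor's formula, it suffices to identify its linear part.

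Let $A,B$ be Euclidean orthonormal vectors with $A\times B=n$. For a variation $\dot g$ of the flat metric, the first variation of the curvature of their span is
$$\partial_A\partial_B\,\dot g(A,B)-\tfrac12\partial_A^2\,\dot g(B,B)-\tfrac12\partial_B^2\,\dot g(A,A)\,.$$
By Equation \eqref{eq metric} we have $\dot g=2\sum_l u_l\,dx_l^2$. The expression above then equals
$$-\sum_l D^2u_l\,(A_lB-B_lA,\,A_lB-B_lA)\,,$$
and $A_lB-B_lA=n\times e_l$.
\end{proof}

\subsection{Metrics of revolution}
Let $\rho$ be a function on a Riemannian surface $(S,h)$. The metric induced on its graph in $S\times\R$ is $\hat h=h+d\rho^2$. Put $W=1+|d\rho|_h^2$. The unit normal of the graph has vertical component $W^{-1/2}$, and the second fundamental form is $W^{-1/2}\Hess_h\rho$. Therefore
\begin{equation}\label{eq graph}
K_{\hat h}=\frac{K_h}{W}+\frac{\det\Hess_h\rho}{W^2}\,,\qquad \Hess_{\hat h}\rho=\frac{\Hess_h\rho}{W}\,.
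\end{equation}

\begin{lemma}\label{lemma revolution}
Suppose that $\rho>0$, that $\Hess_h\rho$ is positive definite, and that
$$\det\Hess_h\rho<-K_h\,.$$
Then the metric $h+d\rho^2+\rho^2dt^2$ on $S\times S^1$ has negative sectional curvature.
\end{lemma}
\begin{proof}
The metric is the warped product $\hat h+\rho^2dt^2$. The eigenvalues of its curvature operator are $K_{\hat h}$ and the two eigenvalues of $-\rho^{-1}\Hess_{\hat h}\rho$. Since $K_h<0$ and $W\geq1$, all three are negative by Equation \eqref{eq graph}.
\end{proof}

\section{A branched cover of the three-torus}\label{sec cover}

Fix an integer $N\geq 1$ and put $a=\pi/(2N)$. We say that $t\in\R/2\pi\Z$ is \emph{even} if it is an even multiple of $a$, and \emph{odd} if it is an odd multiple of $a$. Equivalently, $\sin Nt=0$ in the first case and $\cos Nt=0$ in the second. Define
$$L_l=\{x_j\text{ is even and }x_k\text{ is odd}\}\,,\qquad P_l=\{x_j\text{ is odd or }x_k\text{ is even}\}\,.$$
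Thus $L_l$ is a union of circles in the direction $e_l$, and $P_l$ is a union of two-dimensional tori disjoint from $L_l$. Since $x_k$ is even on $L_j$ and $x_j$ is odd on $L_k$, we have
\begin{equation}\label{eq walls}
L_j\cup L_k\subset P_l\,.
\end{equation}
In particular $L=L_1\cup L_2\cup L_3$ is a disjoint union of circles.

The complement of $P_l$ consists of open prisms $\{|X|<a,|Y|<a\}\times S^1$, one around each component $\{x_j=x_j^0,\,x_k=x_k^0\}$ of $L_l$. Here $X=\pm(x_j-x_j^0)$ and $Y=\pm(x_k-x_k^0)$, with the signs chosen so that $\sin Nx_j=\sin NX$ and $\cos Nx_k=\sin NY$. We write
$$Z=X+iY\,,\qquad r=|Z|\,,$$
and we call a set of the form $\{r\leq \mathrm{const}\}$ in a prism a \emph{tube} around $L_l$. The tubes of radius $a/4$ around the components of $L$ are pairwise disjoint.

\begin{lemma}\label{lemma omega}
There is a smooth function $\omega:\T^3\to\C$ which vanishes exactly on $L$ and coincides with $Z$ near each component of $L$.
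\end{lemma}
\begin{proof}
The function
$$\omega_0=(\sin Nx_1+i\cos Nx_2)(\sin Nx_2+i\cos Nx_3)(\sin Nx_3+i\cos Nx_1)$$
vanishes exactly on $L$. On a thin tube around $L_l$, one factor is $\sin NX+i\sin NY$, and its quotient by $Z$ is close to $N$. Of the other two factors, one has real part close to $\pm1$, and the other has imaginary part close to $\pm1$. Hence $\omega_0=Ze^\lambda$ on the tube minus its axis, for a smooth function $\lambda$. It suffices to multiply $\lambda$ by a function of $r$ which vanishes near the axis and equals $1$ near the boundary of the tube.
\end{proof}

We choose such a function $\omega_1$ for $N=1$. For general $N$ we take $\omega(x)=\omega_1(Nx)/N$, which has the same properties.

\begin{defi}
We set $M_N=\{(x,z)\in\T^3\times\C\,:\,z^2=\omega(x)\}$.
\end{defi}

This is a regular level set, hence a closed orientable three-manifold. The projection $x:M_N\to\T^3$ is a double cover branched along $L$, and $M_N$ is connected because a meridian of $L$ exchanges the two sheets. Over a thin tube around $L_l$, the pair $(z,x_l)$ is a coordinate system on $M_N$, and $Z=z^2$.

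\begin{remark}\label{remark cover}
The map $(x,z)\mapsto(Nx,\sqrt N z)$ is an unbranched covering $M_N\to M_1$ of degree $N^3$.
\end{remark}

\section{The construction of a potential}\label{sec potential}

The aim of this section is to produce the variation which makes the curvature negative away from $L$. The precise form required near $L$ will allow us to apply Lemma \ref{lemma revolution} there.

\begin{prop}\label{prop potential}
There exist a smooth map $\ph:\T^3\setminus L\to\R^3$, a constant $\tau>0$, and a smooth real function $H$ defined near $0\in\C$ with $\Delta H>0$, such that:
\begin{itemize}
\item $\sigma(\ph)$ is positive definite at every point of $\T^3\setminus L$;
\item near each component of $L_l$,
\begin{equation}\label{eq normal form}
\ph_j=\ph_k=-\log|Z|+H(Z)\,,\qquad \ph_l=\tau|Z|^2\,.
\end{equation}
\end{itemize}
\end{prop}
\begin{proof}
We will take $\ph=\ph^0+\tau\ph^1$, where $\sigma(\ph^0)$ is positive semidefinite and $\sigma(\ph^1)$ is positive on its kernel.

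\emph{Step 1: The singular part.}
Let $R$ be a biholomorphism from the square $\{|X|<a,|Y|<a\}$ to the unit disc with $R(0)=0$, and put $\gamma=-\log|R|$. Given $t_0>0$, choose a smooth function $\theta:\R\to\R$ such that
$$\theta=0\text{ on }(-\infty,t_0]\,,\quad \theta''>0\text{ on }(t_0,\infty)\,,\quad \theta''(t)=4e^{-2t}\text{ for large }t\,,\quad \int_\R\theta''=1\,.$$
Then $\theta(t)=t+e^{-2t}+\mathrm{const}$ for large $t$. Let $G_l$ be equal to $\theta\circ\gamma$ on each prism around $L_l$, and to $0$ on $P_l$. This function is smooth on $\T^3\setminus L_l$, is independent of $x_l$, and vanishes near $P_l$. Near $L_l$ it equals $-\log|Z|+H(Z)$, where
$$H=-\log|R/Z|+|R|^2+\mathrm{const}$$
is smooth and satisfies $\Delta H=4|R'|^2>0$.

Since $\gamma$ is harmonic and has no critical points, $s_l=\Delta G_l=\theta''(\gamma)|\nabla\gamma|^2$ extends to a smooth nonnegative function on $\T^3$ whose zero set is
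$$E_l(t_0)=P_l\cup\{\gamma\leq t_0\}\,.$$
These compact sets decrease to $P_l$ as $t_0\to0$.

Define $\ph^0_l=G_j+G_k$. Equation \eqref{eq sigma coeff} gives
\begin{equation}\label{eq sigma zero}
\sigma(\ph^0)=\mathrm{diag}(s_1,s_2,s_3)\,,
\end{equation}
and we use this formula to extend $\sigma(\ph^0)$ continuously across $L$. By \eqref{eq walls}, $G_j$ and $G_k$ vanish near $L_l$. Hence $\ph^0_j=\ph^0_k=G_l$ and $\ph^0_l=0$ near $L_l$.

\emph{Step 2: The smooth part.}
For $x\in\T^3$, let $V_x$ be the span of those $e_l$ for which $x\in P_l$. We claim that there is a smooth map $\ph^1:\T^3\to\R^3$, independent of $t_0$, which equals $|Z|^2e_l$ near $L_l$ and is such that $\sigma(\ph^1)$ is positive definite on $V_x$ for every $x$.

Let $U$ be the union of all tubes of radius $a/4$. Choose a smooth map $\xi:\T^3\to\R^3$ which equals $|Z|^2e_l$ on the tubes of $U$ around $L_l$. On such a tube $V_x$ is orthogonal to $e_l$, so Equation \eqref{eq sigma} gives
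\begin{equation}\label{eq xi}
\sigma(\xi)(n,n)=2|n|^2\qquad\text{for }x\in U,\ n\in V_x\,.
\end{equation}
Choose a smooth function $m:\T^3\to[0,1]$ which vanishes near $L$ and equals $1$ outside $U$. Choose also $A>0$ such that $\sigma(\xi)(n,n)+A\geq 2$ at all points, for all unit vectors $n$.

For every $\eta\in(0,1)$ there is a smooth $a$-periodic function $b$ with
$$|b|\leq\eta\,,\qquad |b'|\leq\eta\,,\qquad b''\geq-\eta\,,\qquad b''\geq1\text{ on }a\Z\,.$$
Indeed, take a nonnegative $a$-periodic function which equals $2$ on $a\Z$ and has very small mean. Subtract its mean, and then take the primitive of mean zero twice. We set
$$\ph^1_l=\xi_l+A\,m\,\big(b(x_j)+b(x_k)\big)\,.$$
When we apply Equation \eqref{eq sigma coeff}, every term containing a derivative of $m$ also contains a factor $b$ or $b'$. Hence, for unit vectors $n$,
$$\sigma(\ph^1)(n,n)=\sigma(\xi)(n,n)+A\,m\sum_l\big(b''(x_j)+b''(x_k)\big)n_l^2+O(\eta)\,,$$
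with a constant depending only on $A$ and $m$. If $n\in V_x$ and $n_l\neq0$, then $x_j$ or $x_k$ is a multiple of $a$, so that $b''(x_j)+b''(x_k)\geq1-\eta$. Thus, for unit vectors $n\in V_x$,
$$\sigma(\ph^1)(n,n)\geq\sigma(\xi)(n,n)+A\,m-O(\eta)\geq 2-O(\eta)\,.$$
The last inequality follows from \eqref{eq xi} on $U$, and from the choice of $A$ outside $U$. Fixing a small $\eta$ proves the claim.

\emph{Step 3: The choice of $t_0$ and $\tau$.}
If $t_0$ is small, then $\sigma(\ph^1)$ is positive definite on the kernel of $\sigma(\ph^0)$ at every point of $\T^3$. Otherwise, along a sequence $t_0\to0$, we would find points $x^\nu\to x$ and unit vectors $n^\nu\to n$ in the kernel with $\sigma(\ph^1)(n^\nu,n^\nu)\leq 0$. If $n_l\neq0$, then by \eqref{eq sigma zero} the point $x^\nu$ lies in the corresponding set $E_l(t_0)$ for large $\nu$, and therefore $x\in P_l$. Hence $n\in V_x$, which contradicts Step 2.

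Fix such a $t_0$. On the compact subset of $\T^3\times S^2$ where $\sigma(\ph^1)(n,n)\leq0$, the function $\sigma(\ph^0)(n,n)$ has a positive lower bound. Everywhere else it is nonnegative. It follows that $\sigma(\ph^0+\tau\ph^1)$ is positive definite for small $\tau>0$. Equation \eqref{eq normal form} holds by the descriptions of $\ph^0$ and $\ph^1$ near $L_l$.
\end{proof}

\section{Resolution of the branch locus}\label{sec resolution}

In this section we define the radial graph near the branch locus. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\subsection{A model surface}
For $c\geq0$, consider the map $\Theta:\C\to\C\times\R^2$ given by
$$\Theta(\zeta)=\big(\zeta^2,\ \re\zeta+c\,\chi(|\zeta|)\im\zeta,\ \re\zeta-c\,\chi(|\zeta|)\im\zeta\big)\,.$$

\begin{lemma}\label{lemma model}
For small $c>0$, the map $\Theta$ is an immersion and its induced metric $h_*$ has negative curvature. Moreover, there is a smooth even function $\psi:\C\to\R$ such that $\Hess_{h_*}\psi$ is positive definite and $\psi(\zeta)=|\zeta|^4$ outside a compact set.
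\end{lemma}
\begin{proof}
For every $c>0$, on the disc $|\zeta|\leq1$ the map $\Theta$ is the composition of $\zeta\mapsto(\zeta^2,\zeta)$ with a real linear isomorphism of $\R^4$. It is therefore an immersion there, and its height function in any nonzero direction is $\re(\alpha\zeta^2+\beta\zeta)$ with $(\alpha,\beta)\neq(0,0)$. If the direction is normal at some point, the height function has a critical point, and so $\alpha\neq0$. Hence the shape operator of every nonzero normal vector has negative determinant. The curvature is negative by the Gauss equation.

For $c=0$ and $\zeta\neq0$, the image of $\Theta$ is locally congruent to the graph in $\R^3$ of the function $\sqrt2\re\sqrt Z$, where $Z=\zeta^2$. This function is harmonic and its Hessian does not vanish, so the curvature is negative. This covers the region $|\zeta|\geq2$, where $\Theta$ does not depend on $c$. By continuity it also covers the compact annulus $1\leq|\zeta|\leq2$ when $c$ is small.

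We now construct $\psi$. For $|\zeta|\geq2$ we have $h_*=|dZ|^2+2(d\re\sqrt Z)^2$, whose Christoffel symbols in the coordinate $Z$ are $O(|Z|^{-2})$. The function $\psi_1=|Z|^2=|\zeta|^4$ therefore has Hessian $2|dZ|^2+O(|Z|^{-1})$. This is positive definite for $|\zeta|\geq\Lambda_0$, if $\Lambda_0$ is large.

Since $\Theta$ is proper, $h_*$ is complete, and $(\C,h_*)$ is a Hadamard surface. If $d$ is the distance from the origin, then $d^2$ is smooth and has positive definite Hessian. It is even, because $\zeta\mapsto-\zeta$ is an isometry of $h_*$. Integrating along rays gives $d\leq C(1+|\zeta|^2)$. Put $\psi_2=\Lambda_0^4+2+\eta\,d^2$, with $\eta>0$ so small that $\psi_1-\psi_2\to+\infty$ at infinity.

Let $\mu$ be a smooth convex function on $\R$ with $\mu(t)=|t|$ for $|t|\geq1$, and define
$$\psi=\tfrac12\big(\psi_1+\psi_2+\mu(\psi_1-\psi_2)\big)\,.$$
Then $\psi=\psi_2$ near the disc $|\zeta|\leq\Lambda_0$, and $\psi=\psi_1$ outside a compact set. Finally,
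$$\Hess_{h_*}\psi=\frac{1+\mu'}2\Hess_{h_*}\psi_1+\frac{1-\mu'}2\Hess_{h_*}\psi_2+\frac{\mu''}2\,(d\psi_1-d\psi_2)^2$$
is positive definite for $|\zeta|\geq\Lambda_0$ as well, since $|\mu'|\leq1$ and $\mu''\geq0$.
\end{proof}

From now on $c$ and $\psi$ are fixed.

\subsection{Truncation of the poles}\label{subsec truncation}
Fix $r_0\in(0,1/8]$ so small that the tubes of radius $3r_0$ are pairwise disjoint and that, on each of them, $\omega=Z$, Equation \eqref{eq normal form} holds and $\Delta H>0$. Fix also a smooth function $\ell:\C\to\R$ with $\ell(Z)=0$ for $|Z|\leq1/2$ and $\ell(Z)=\log|Z|$ for $|Z|\geq1$. For small $\eps>0$, put
\begin{equation}\label{eq scales}
\delta=\eps^{3/2}\,,\qquad r_1=\eps^{3/4}\,.
\end{equation}
The function
$$G^\eps(Z)=H(Z)-\log r_1-\ell(Z/r_1)$$
is smooth, and it coincides with $-\log|Z|+H(Z)$ for $r\geq r_1$. On the part of $M_N$ which lies over a tube $\{r\leq r_0\}$ around $L_l$, we set
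$$v=\eps\re z+\delta\,G^\eps(z^2)$$
and
\begin{equation}\label{eq inner}
\begin{aligned}
u_j&=v+\eps c\,\chi(|z|/\eps)\im z\,,\\
u_k&=v-\eps c\,\chi(|z|/\eps)\im z\,,\\
u_l&=\delta\tau\eps^4\,\psi(z/\eps)\,.
\end{aligned}
\end{equation}
These are smooth functions of $z$, and they tend to zero uniformly as $\eps\to0$.

\begin{prop}\label{prop inner}
For all sufficiently small $\eps$, the tensor $g_u$ defined by \eqref{eq inner} is a Riemannian metric of negative sectional curvature over the tube $\{r\leq r_0\}$.
\end{prop}
\begin{proof}
By Equation \eqref{eq metric}, $g_u=h+d\rho^2+\rho^2dx_l^2$, where $\rho=1+u_l$ and
$$h=(1+u_j)^2dX^2+(1+u_k)^2dY^2+du_j^2+du_k^2$$
are defined on the disc $|z|^2\leq r_0$. We check that $h$ is a metric and that the hypotheses of Lemma \ref{lemma revolution} hold. We treat separately the regions $|z|\geq\Lambda\eps$ and $|z|\leq\Lambda\eps$. Here $\Lambda\geq2$ is a constant independent of $\eps$, so large that $\psi=|\zeta|^4$ for $|\zeta|\geq\Lambda$, and it will be fixed in Step 2.

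\emph{Step 1: The curvature of $h$ for $\Lambda^2\eps^2\leq r\leq r_0$.}
In this region we use $Z$ as a local coordinate. We have $u_j=u_k=v$, so that
\begin{equation}\label{eq middle}
h=(1+v)^2|dZ|^2+2\,dv^2\,,\qquad \rho=1+\delta\tau|Z|^2\,.
\end{equation}
We apply Equation \eqref{eq graph} to the conformal metric $(1+v)^2|dZ|^2$ and the function $\sqrt2\,v$. This gives
\begin{equation}\label{eq curvature}
(1+v)^4\,W^2K_h=W\big(|\nabla v|^2-(1+v)\Delta v\big)+2\det(D^2v+E)\,,
\end{equation}
where the determinant is Euclidean and
$$W=1+\frac{2|\nabla v|^2}{(1+v)^2}\,,\qquad E=\frac{|\nabla v|^2|dZ|^2-2\,dv^2}{1+v}\,.$$

In the following estimates, constants and terms $o(1)$ are uniform in $r$ and in $\Lambda\geq2$. The function $v_0=\eps\re\sqrt Z$ is harmonic, its gradient has norm $\eps/(2r^{1/2})$, and its Hessian has eigenvalues $\pm\eps/(4r^{3/2})$. For $p=1,2$, the derivatives of order $p$ of $\ell(Z/r_1)$ vanish for $r\leq r_1/2$ and are $O(r^{-p})$ elsewhere. The derivatives of $H$ are bounded. Hence, by \eqref{eq scales},
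\begin{equation}\label{eq comparison}
\frac{|\nabla(v-v_0)|}{\eps r^{-1/2}}+\frac{|D^2(v-v_0)|}{\eps r^{-3/2}}\leq C\,\frac{\delta}{\eps}\,r_1^{-1/2}=C\eps^{1/8}\,.
\end{equation}
In particular, for small $\eps$,
\begin{equation}\label{eq bounds}
|\nabla v|^2\leq\frac{\eps^2}{r}\leq\frac14\,,\qquad |D^2v|\leq\frac{\eps}{r^{3/2}}\,,\qquad 1\leq W\leq2\,.
\end{equation}

We can now estimate the three terms in \eqref{eq curvature}. Since $E=O(\eps^2/r)=o(\eps r^{-3/2})$, Equation \eqref{eq comparison} gives
$$2\det(D^2v+E)=-\big(1+o(1)\big)\frac{\eps^2}{8r^3}\,.$$
Since $r\leq1/8$, we have
$$W|\nabla v|^2\leq\frac{2\eps^2}{r}\leq\frac{\eps^2}{32r^3}\,.$$
Finally, $\Delta v=\delta\Delta H-\delta r_1^{-2}(\Delta\ell)(Z/r_1)$. The first summand is positive. The second vanishes for $r\geq r_1$, while for $r\leq r_1$ its absolute value is at most $C\delta r_1^{-2}\leq C\delta r_1/r^3$. Therefore
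$$-\Delta v\leq C\eps^{1/4}\,\frac{\eps^2}{r^3}\,.$$
For small $\eps$, the right-hand side of \eqref{eq curvature} is thus at most $-\eps^2/(16r^3)$. Using $W\leq2$, $v=o(1)$ and $r\leq1/8$, we conclude that
\begin{equation}\label{eq negative}
K_h\leq-\eps^2\,.
\end{equation}

\emph{Step 2: The Hessian of $\rho$ for $\Lambda^2\eps^2\leq r\leq r_0$.}
By \eqref{eq middle} and \eqref{eq bounds}, for small $\eps$ we have $\frac12|dZ|^2\leq h\leq2|dZ|^2$. The Christoffel symbols $\Gamma$ of $h$ then satisfy
$$r\,|\Gamma|\leq C\,r\,|\nabla v|\,\big(1+|D^2v|\big)\leq C\Big(\eps\sqrt r+\frac{\eps^2}{r}\Big)\leq C(\eps+\Lambda^{-2})\,.$$
Since $\Hess_h|Z|^2=2|dZ|^2+O(r|\Gamma|)$, we can fix $\Lambda$ so that, for all small $\eps$,
$$|dZ|^2\leq\Hess_h|Z|^2\leq3|dZ|^2\,.$$
Hence $\Hess_h\rho$ is positive definite, and its determinant is at most $36\tau^2\delta^2=36\tau^2\eps^3$. By \eqref{eq negative}, this is less than $-K_h$ for small $\eps$.

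\emph{Step 3: The region $|z|\leq\Lambda\eps$.}
Put $z=\eps\zeta$, so that $\zeta$ ranges over the fixed disc $|\zeta|\leq\Lambda$. For small $\eps$ we have $r\leq\Lambda^2\eps^2<r_1/2$, and so $\ell(Z/r_1)=0$. Equation \eqref{eq inner} becomes
$$(Z,u_j,u_k)=\eps^2\,\Theta(\zeta)+\delta\big(H(\eps^2\zeta^2)-\log r_1\big)\,(0,1,1)\,.$$
As functions of $\zeta$, both $u_j$ and $u_k$ tend to zero with all their derivatives. Moreover $\eps^{-2}d(Z,u_j,u_k)=d\Theta+O(\delta)$, again with all derivatives. It follows that $\eps^{-4}h$ converges smoothly to $h_*$ on the disc.

By Lemma \ref{lemma model}, for small $\eps$ the tensor $h$ is a metric and $K_h\leq-c_1\eps^{-4}$, for some constant $c_1>0$. Since $\rho=1+\delta\tau\eps^4\psi(\zeta)$, the eigenvalues of $\Hess_h\rho$ with respect to $h$, divided by $\delta\tau$, converge uniformly to those of $\Hess_{h_*}\psi$ with respect to $h_*$. Hence $\Hess_h\rho$ is positive definite and has determinant $O(\delta^2)$. The hypotheses of Lemma \ref{lemma revolution} therefore hold in this region too.
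\end{proof}

\section{Existence of negatively curved submanifolds}\label{sec existence}

It remains to extend the function of Proposition \ref{prop inner} to the whole of $M_N$, and to separate the two sheets.

\begin{proof}[Proof of Theorem \ref{thm main}]
We keep the notation of Subsection \ref{subsec truncation}. In particular $N$, $\ph$ and $r_0$ are fixed.

\emph{Step 1: A variation in the kernel of $\sigma$.}
Over a tube of radius $3r_0$ around $L_l$, with its axis removed, define
$$\Phi=\tfrac4{15}\,\chi(r/r_0)\re(z^5)\,,\qquad w=\Phi_{XX}\,e_j-\Phi_{YY}\,e_k\,,$$
where derivatives are taken in the local coordinate $Z=z^2$. We do this for every component of $L$, and extend $w$ by zero. As $w_l=0$ and $w$ does not depend on $x_l$, Equation \eqref{eq sigma coeff} shows that the only coefficient of $\sigma(w)$ which could be nonzero is $\sigma(w)_{ll}=\Phi_{XXYY}-\Phi_{YYXX}$. Hence
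\begin{equation}\label{eq kernel}
\sigma(w)=0\,.
\end{equation}
For $r\leq r_0$ we have $\Phi=\frac4{15}\re Z^{5/2}$, and therefore $w=(\re z)(e_j+e_k)$. In particular $w$ extends smoothly to $M_N$.

\emph{Step 2: A negatively curved immersion.}
Define $u:M_N\to\R^3$ by Equation \eqref{eq inner} over the tubes $\{r\leq r_0\}$, and by
\begin{equation}\label{eq outer}
u=\delta\ph+\eps w
\end{equation}
elsewhere. If $\eps$ is small and $r_0/2\leq r\leq r_0$, then $G^\eps=-\log|Z|+H$, $\chi(|z|/\eps)=0$ and $\eps^4\psi(z/\eps)=|Z|^2$. By \eqref{eq normal form}, the formulas \eqref{eq inner} and \eqref{eq outer} agree there. Hence $u$ is smooth, and it tends to zero uniformly as $\eps\to0$.

Let $M'\subset M_N$ be the compact set obtained by removing the preimages of the open tubes $\{r<r_0\}$. On $M'$ the projection to $\T^3$ is a local diffeomorphism, so $f_u$ is an immersion. The maps $\ph$ and $w$ do not depend on $\eps$, so the $2$-jet of $u$ is $O(\eps)$ on $M'$. By Proposition \ref{prop potential}, there is $c_2>0$ such that $\sigma(\ph)(n,n)\geq c_2$ on $M'$ for all unit vectors $n$. Lemma \ref{lemma linear} and Equation \eqref{eq kernel} then show that every sectional curvature on $M'$ satisfies
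$$K\leq-c_2\,\eps^{3/2}+O(\eps^2)\,.$$
Together with Proposition \ref{prop inner}, this proves that for small $\eps$ the map $f_u:M_N\to\R^6$ is an immersion with negative sectional curvature. We fix such an $\eps$.

\emph{Step 3: Separation of the sheets.}
The point $f_u(x,z)$ determines both $x$ and $u(x,z)$. A radial graph is therefore injective if the odd part
$$u^-(x,z)=\tfrac12\big(u(x,z)-u(x,-z)\big)$$
is nonzero whenever $z\neq0$. Since $\psi$ is even, for our function $u$ we have
$$u^-=\eps w+\eps c\,\chi(|z|/\eps)(\im z)(e_j-e_k)$$
over the tubes $\{r\leq 2r_0\}$ around $L_l$, and $u^-=0$ elsewhere.

Choose a smooth family of injective real linear maps $B_x:\C\to\R^3$, $x\in\T^3$, such that on the tubes $\{r\leq2r_0\}$ around $L_l$,
$$B_x(z)=(\im z)(e_j-e_k)+(\re z)\,e_l\,.$$
This is possible because the space of injective linear maps $\R^2\to\R^3$ is connected: in each shell $2r_0\leq r\leq3r_0$ we join the prescribed map to one fixed map. For $\kappa>0$, put $\tilde u=u+\kappa B_x(z)$. Its odd part is $\tilde u^-=u^-+\kappa B_x(z)$.

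We claim that $\tilde u^-\neq0$ for $z\neq0$. Outside the tubes of radius $2r_0$, this follows from the injectivity of $B_x$. Inside such a tube, the component of $\tilde u^-$ along $e_l$ is $\kappa\re z$, so we may assume that $\re z=0$. The reflection $z\mapsto-\bar z$ fixes this point, covers the reflection $Y\mapsto-Y$, and changes the sign of $\Phi$. Thus $\Phi$ is locally an odd function of $Y$, and both $\Phi_{XX}$ and $\Phi_{YY}$ vanish at the point. Consequently $w=0$ there, and
$$\tilde u^-=\big(\eps c\,\chi(|z|/\eps)+\kappa\big)(\im z)(e_j-e_k)\neq0\,.$$

Hence $f_{\tilde u}$ is injective. As $M_N$ is compact, for small $\kappa$ it is still an immersion with negative sectional curvature, and so it is the required embedding. Its image is as close to the Clifford torus as we wish, if $\eps$ and $\kappa$ are small.

\emph{Step 4: The manifolds are distinct.}
The simplicial volume of a closed orientable manifold is a homotopy invariant, is multiplicative under finite coverings, and is positive in negative sectional curvature \cite{gromovvol}. By Remark \ref{remark cover} we have $\|M_N\|=N^3\|M_1\|$, and $\|M_1\|>0$ by Step 2. So no two of the $M_N$ are homotopy equivalent.
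\end{proof}

\begin{proof}[Proof of Corollary \ref{cor euclidean}]
By Whitney's approximation theorem \cite{whitney}, a compact smooth submanifold of Euclidean space can be approximated in the $C^2$ topology by real analytic submanifolds. By the Gauss equation, sufficiently close approximations of the examples of Theorem \ref{thm main} still have negative sectional curvature. This gives examples for all $q\geq6$. Conversely, by \cite{chernkuiper} a closed three-manifold with $K\leq0$ has no smooth isometric immersion in $\R^5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor riemannian}]
Let $g$ be the metric of the ambient manifold, and $q\geq6$ its dimension. Choose a chart with values in $\R^q$ in which $g$ is Euclidean at the origin. Let $f:M_1\to\R^6\subset\R^q$ be an embedding given by Theorem \ref{thm main}. For small $t>0$ the image of $tf$ lies in the chart, and $t^{-2}(tf)^*g$ converges smoothly, as $t\to0$, to the metric induced by $f$ from $\R^6$. Hence $(tf)^*g$ has negative sectional curvature for small $t$.
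\end{proof}

\begin{thebibliography}{CFM15}

\bibitem[CFM15]{cfm}
S.~Canevari, G.~M. de~Freitas and F.~Manfio, \emph{Submanifolds with nonpositive extrinsic curvature}, arXiv:1507.02523 (2015).

\bibitem[CK52]{chernkuiper}
S.-S. Chern and N.~H. Kuiper, \emph{Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space}, Ann. of Math. (2) \textbf{56} (1952), 422--430.

\bibitem[Gro82]{gromovvol}
M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982), 5--99.

\bibitem[Gro87]{gromovhyp}
M.~Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Math. Sci. Res. Inst. Publ. 8, Springer, 1987, 75--263.

\bibitem[Gro17]{gromovnash}
M.~Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. \textbf{54} (2017), 173--245.

\bibitem[GT87]{gromovthurston}
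M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.

\bibitem[Gui26]{guimaraes}
F.~Guimar\~aes, \emph{A proper real analytic isometric embedding of $\mathbb H^2$ into $\R^4$ and smooth isometric immersions of $\mathbb H^n$ into $\R^{2n}$}, arXiv:2612.45043 (2026).

\bibitem[G\"un91]{gunther}
M.~G\"unther, \emph{Isometric embeddings of Riemannian manifolds}, in Proceedings of the International Congress of Mathematicians (Kyoto, 1990), Math. Soc. Japan, 1991, 1137--1143.

\bibitem[Max70]{maxwell}
J.~C. Maxwell, \emph{On reciprocal figures, frames, and diagrams of forces}, Trans. Roy. Soc. Edinburgh \textbf{26} (1870), 1--40.

\bibitem[Nas56]{nash}
J.~Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. (2) \textbf{63} (1956), 20--63.

\bibitem[O'N60]{oneill}
B.~O'Neill, \emph{Immersion of manifolds of nonpositive curvature}, Proc. Amer. Math. Soc. \textbf{11} (1960), 132--134.

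\bibitem[Ope26]{openai}
OpenAI, \emph{Smooth isometric immersions of closed surfaces into Euclidean four-space}, preprint (2026), github.com/openai/math.

\bibitem[Ots53]{otsuki}
T.~Otsuki, \emph{On the existence of solutions of a system of quadratic equations and its geometrical application}, Proc. Japan Acad. \textbf{29} (1953), 99--100.

\bibitem[Roz62]{rozendorn}
\`E.~R. Rozendorn, \emph{On complete surfaces of negative curvature $K\leq-1$ in the Euclidean spaces $E_3$ and $E_4$}, Mat. Sb. (N.S.) \textbf{58(100)} (1962), 453--478.

\bibitem[Thu80]{thurston}
W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1980.

\bibitem[Tom39]{tompkins}
C.~Tompkins, \emph{Isometric embedding of flat manifolds in Euclidean space}, Duke Math. J. \textbf{5} (1939), 58--61.

\bibitem[Whi36]{whitney}
H.~Whitney, \emph{Differentiable manifolds}, Ann. of Math. (2) \textbf{37} (1936), 645--680.

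\end{thebibliography}

\end{document}
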